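\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label={\normalfont(\arabic*)},topsep=2pt,itemsep=1pt}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bd}{\mathbf d}
\newcommand{\cN}{\mathcal N}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\rk}{rk}
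\DeclareMathOperator{\rann}{r.ann}

\title{A Classification of Dual Reflection Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite group is a dual reflection group if it grades a noetherian Artin--Schelter regular domain $A$, generated in degree one, so that the identity component $A_e$ is again regular. Crawford has constructed such groups from involutive solutions to the set-theoretic Yang--Baxter equation. We prove that, when this construction is given one parameter for each orbit of the solution, it produces every dual reflection group. We also characterise the gradings for which $A_e$ is regular. It follows that dual reflection groups are solvable and that the only nonabelian dihedral one has order $8$. If $A_e$ has no elements of degree one, then $A$ is a twisted structure algebra. In the course of describing $A$, we show that every noetherian Artin--Schelter regular algebra is a domain.
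\end{abstract}

\maketitle

\section{Introduction}

The Chevalley--Shephard--Todd Theorem identifies the finite linear groups with polynomial invariant rings as the reflection groups, and these have been classified. Noncommutative invariant theory asks for results of the same kind when the polynomial ring is replaced by an Artin--Schelter (AS) regular algebra $A$ and the group by a semisimple Hopf algebra.

After group algebras, the first Hopf algebras to consider are their duals. An action of $(\Bbbk G)^*$ on $A$ is a $G$-grading, and the invariant ring is the identity component $A_e$. Following Kirkman--Kuzmanovich--Zhang \cite{KKZ}, we call $G$ a \emph{dual reflection group} if it grades a noetherian AS regular domain $A$, generated in degree one, inner-faithfully and with $A_e$ AS regular. They found necessary conditions on $G$ and left the classification open. The nonabelian dual reflection groups have since been determined for algebras of dimension two by Crawford \cite{Cr1} and of dimension three by Buzaglo--Rogalski \cite{BR}. Examples in dimension four appear in \cite{GKMV,BR}.

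Crawford \cite{Cr2} recently traced many of these examples to the Yang--Baxter equation. A finite, nondegenerate, involutive solution amounts to a \emph{cycle set} $(X,*)$. Its \emph{structure monoid} is
\[
M=\langle\, X \mid x(x*y)=y(y*x) \text{ for } x,y\in X\,\rangle ,
\]
and it comes with a homomorphism $\lambda:M\to\Sym(X)$ and a bijection $\nu:\NN^X\to M$; see Section \ref{sec:prelim}. Building on \cite{GV,De}, he proved the following.

\begin{theorem}[{\cite[Theorem 1.2]{Cr2}}]\label{thm:Crawford}
Let $X$ be a cycle set of size $n$ and Dehornoy class $c$, and let $k\geqslant1$. The quotient of $M$ by the relations $\nu(ck\,x)=1$, for $x\in X$, is a group of order $(ck)^n$. It is a dual reflection group for every cocycle twist $\Bbbk^\alpha M$ of $\Bbbk M$.
\end{theorem}

In this paper we extend this construction and prove its converse. The converse holds in every dimension, with no assumption on the relations or Hilbert series of $A$.

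\subsection{Main results}

A \emph{weight} on a cycle set $X$ is a family $\bd=(d_x)_{x\in X}$ of integers $d_x\geqslant2$ with $d_{x*y}=d_y$ and $\lambda_{\nu(d_xx)}=\id$ for all $x,y\in X$. We write $G(X,\bd)$ for the quotient of $M$ by the relations $\nu(d_xx)=1$. It is a group of order $\prod_x d_x$, and the nontrivial groups in Theorem \ref{thm:Crawford} are those with constant weight.

\begin{theorem}[Theorem \ref{thm:groups} and Corollary \ref{cor:dimension}]\label{thm:introGroups}
For a finite group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ is a dual reflection group;
\item $G\cong G(X,\bd)$ for some finite cycle set $X$ and weight $\bd$;
\item for some $d_1,\dots,d_n\geqslant2$, the group $G$ acts simply transitively on $\ZZ/d_1\times\dots\times\ZZ/d_n$, each element acting by a permutation of coordinates with equal moduli followed by a translation.
\end{enumerate}
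Moreover, $G$ is a dual reflection group for some algebra of global dimension $m$ if and only if one can take $|X|\leqslant m$ in {\normalfont(2)}.
\end{theorem}

This is deduced from a Chevalley--Shephard--Todd Theorem for group coactions. We write $a\sim b$ when $a\in\Bbbk^\times b$.

\begin{theorem}[Theorem \ref{thm:criterion}]\label{thm:introCriterion}
Let a finite group $G$ grade a noetherian AS regular domain $A$, generated in degree one, inner-faithfully, and put $U=A_1\cap A_e$. Then $A_e$ is AS regular if and only if $\bigoplus_{g\neq e}(A_1\cap A_g)$ has a $G$-homogeneous basis $X$, with a cycle set structure and a weight $\bd$, such that:
\begin{enumerate}
\item $xU=Ux$ for all $x\in X$;
\item $x(x*y)\sim y(y*x)$ in $A$ for all $x,y\in X$; and
\item $x\mapsto\deg_Gx$ induces an isomorphism $G(X,\bd)\to G$.
\end{enumerate}
\end{theorem}

We can also describe the algebra $A$.

\begin{theorem}[Theorem \ref{thm:structure}]\label{thm:introStructure}
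Suppose that $G$ is a dual reflection group for an algebra $A$ of global dimension $m$. Then $X$ generates a subalgebra $\Bbbk^\alpha M$ over which $A$ is free, and $A/\langle X\rangle$ is AS regular of dimension $m-|X|$. In particular, if $A_1\cap A_e=0$ then $A\cong\Bbbk^\alpha M$.
\end{theorem}

Buzaglo--Rogalski conjecture that $A$ has binomial relations when $A_1\cap A_e=0$, and they prove this for nonabelian gradings in dimension three \cite[Conjecture 1.4]{BR}. Their statement does not assume that $A$ is noetherian. Theorem \ref{thm:introStructure} and the next result prove it for all noetherian $A$.

\begin{theorem}[Theorem \ref{thm:domain}]\label{thm:introDomain}
Every noetherian AS regular algebra is a domain.
\end{theorem}

This was known in small dimensions \cite{ATV}, for Auslander regular algebras \cite{Lev}, for PI algebras \cite{SZ}, and for algebras with enough normal elements \cite{Zh}. We have not found the general case in the literature. It is used in the proof of Theorem \ref{thm:introStructure}, and it makes the word ``domain'' redundant above. The equivalences in Theorems \ref{thm:introGroups} and \ref{thm:introCriterion} do not depend on it. We do not know whether the noetherian hypothesis or generation in degree one can also be removed.

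We end with some applications. The covariant ring of a dual reflection group is a complete intersection of GK type, which answers \cite[Question 0.7]{KKZ} for group coactions. Every dual reflection group is solvable. Finally, no dihedral group of order greater than $8$ is a dual reflection group. This point was raised in \cite{GKMV}, and was settled in \cite{Cr2} for the groups of Theorem \ref{thm:Crawford}.

\section{Preliminaries}\label{sec:prelim}

The base field $\Bbbk$ is algebraically closed of characteristic $0$. Modules are graded right modules unless we say otherwise, and $H_K(t)$ is the Hilbert series of $K$.

\subsection{Artin--Schelter regular algebras}

A connected graded algebra $A$ is \emph{AS regular of dimension $m$} if it has finite GK dimension and global dimension $m$ and if, on both sides, $\Ext^i_A(\Bbbk,A)$ is zero for $i\neq m$ and one-dimensional for $i=m$.

Suppose that $A$ is also noetherian. A finitely generated module $K$ then has a finite free resolution, so $H_K=\chi_KH_A$ for some $\chi_K\in\ZZ[t^{\pm1}]$. These series converge for $0<t<1$. The following is a form of the multiplicity argument of \cite{ATV}.

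\begin{lemma}\label{lem:dichotomy}
Let $A$ be noetherian and AS regular. Let $L$ be a finitely generated module with $H_L=(1-t)^sH_A$, where $s\geqslant0$, and let $L'\subseteq L$ be a submodule. Then one of $H_{L'}/H_L$ and $H_{L/L'}/H_L$ tends to $0$ as $t\to1^-$.
\end{lemma}
\begin{proof}
For $0<t<1$ we have $0\leqslant\chi_{L'}(t)\leqslant(1-t)^s$, so $(1-t)^s$ divides $\chi_{L'}$ in $\ZZ[t^{\pm1}]$. The two ratios therefore tend to nonnegative integers whose sum is $1$.
\end{proof}

\subsection{Group coactions}

Gradings by a finite group $G$ are always assumed to be compatible with the $\NN$-grading. They are also assumed to be \emph{inner-faithful}, meaning that $\{g\mid A_g\neq0\}$ generates $G$. We abbreviate $\deg_Ga$ to $\bar a$. When we say that $G$ is a dual reflection group \emph{for} $A$, it is understood that $A$ is a noetherian AS regular domain generated in degree one. The subring $A_e$ is then noetherian, because $IA\cap A_e=I$ for each right ideal $I$ of $A_e$, and similarly on the left.

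\begin{theorem}[{\cite[Theorem 0.3]{KKZ}}]\label{thm:KKZ}
Let $G$ be a dual reflection group for $A$, and write $B=A_e$. There are nonzero homogeneous elements $f_g$, with $f_e=1$, such that $A_g=f_gB=Bf_g$ for all $g\in G$. If $X=\{f_g\mid\deg f_g=1\}$, then $A_1=B_1\oplus\bigoplus_{x\in X}\Bbbk x$. The elements $\bar x$ generate $G$, and $\deg f_g$ is the length of a shortest word in them which represents $g$.
\end{theorem}

It follows that each $f_g$ is a scalar multiple of a word in $X$. It also follows that $H_A=PH_B$, where $P(t)=\sum_gt^{\deg f_g}$ is the \emph{Poincar\'e polynomial}. Note that $P(1)=|G|$.

\subsection{Cycle sets and structure monoids}

A \emph{cycle set} is a set $X$, always finite here, with a binary operation $*$ such that the maps $L_x:y\mapsto x*y$ are bijective and
\begin{equation}\label{eq:cycle}
L_{x*y}L_x=L_{y*x}L_y\quad\text{for all }x,y\in X.
\end{equation}
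By \cite{Ru}, the rule $r(x,x*y)=(y,y*x)$ matches cycle sets with finite, nondegenerate, involutive solutions $r$ to the Yang--Baxter equation.

Let $M$ be the structure monoid of $X$ and let $\alpha:M\times M\to\Bbbk^\times$ be a normalised $2$-cocycle. The \emph{twisted structure algebra} $\Bbbk^\alpha M$ has basis $M$ and product $u\cdot v=\alpha(u,v)uv$. It is defined by quadratic binomial relations. By \cite{GV}, it is a noetherian AS regular domain of dimension $|X|$ with Hilbert series $(1-t)^{-|X|}$; see also \cite[Theorem 1.1]{Cr2}.

\subsection{\texorpdfstring{$I$}{I}-structures}

By \eqref{eq:cycle}, there is a homomorphism $\lambda:M\to\Sym(X)$ with $\lambda_x=L_x^{-1}$. We write $\NN^X$ additively, with basis $X$, and put $|a|=\sum_xa_x$. By \cite{GV} and \cite[Section 4]{De}, there is a bijection $\nu:\NN^X\to M$, called the \emph{$I$-structure}, with $\nu(0)=1$, $\nu(x)=x$ and
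\begin{equation}\label{eq:I}
\nu(a)\nu(b)=\nu\big(a+\lambda_{\nu(a)}(b)\big)\quad\text{for all }a,b\in\NN^X.
\end{equation}
Thus $\nu(a)$ has length $|a|$, and $\nu(a)M=\{\nu(b)\mid b\geqslant a\}$ for the coordinatewise order. The permutation called $\psi_a$ in \cite{Cr2} is $\lambda_{\nu(a)}^{-1}$. We say that $X$ has \emph{Dehornoy class} $c$ if $\lambda_{\nu(cx)}=\id$ for all $x\in X$.

\section{Dual reflection groups are weighted Dehornoy quotient groups}

\subsection{Weighted Dehornoy quotient groups}

Given integers $d_x\geqslant2$ for $x\in X$, set
\[
Z_\bd=\prod_{x\in X}\ZZ/d_x,\qquad W_\bd=Z_\bd\rtimes\{\sigma\in\Sym(X)\mid d_{\sigma(x)}=d_x\text{ for all }x\}.
\]
An element $(a,\sigma)\in W_\bd$ acts on $Z_\bd$ by $v\mapsto a+\sigma(v)$. When $X$ is a cycle set, we also write
\[
z_x=\nu(d_xx),\qquad \mathcal B=\{a\in\NN^X\mid a_x<d_x\text{ for all }x\}.
\]
For constant weights, part (1) of the next lemma is due to Dehornoy \cite[Section 5]{De}.

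\begin{lemma}\label{lem:weighted}
\begin{enumerate}
\item Let $\bd$ be a weight on a cycle set $X$. Then $uz_x=z_{\lambda_u(x)}u$ for all $u\in M$, and each element of $M$ is a product of elements $z_x$ and one $\nu(a)$ with $a\in\mathcal B$. The quotient $G(X,\bd)$ is a group, $\nu$ induces a bijection $\mathcal B\to G(X,\bd)$, and $G(X,\bd)$ embeds in $W_\bd$ as a simply transitive subgroup.
\item Every simply transitive subgroup of a group $W_\bd$ arises in this way.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:I}, we have $z_x\nu(a)=\nu(a+d_xx)$ and $uz_x=z_{\lambda_u(x)}u$. This gives the first two claims, and shows that $\mathcal B\to G(X,\bd)$ is onto. Again by \eqref{eq:I}, the map
\[
\pi:M\to W_\bd,\qquad \nu(a)\mapsto(a,\lambda_{\nu(a)})
\]
is a homomorphism. It sends each $z_x$ to $1$ and is injective on $\nu(\mathcal B)$, so it identifies $G(X,\bd)$ with $\pi(M)$. The latter is a submonoid of a finite group, hence a subgroup. It contains exactly one element sending $0$ to any given point of $Z_\bd$.

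(2) Let $G\leqslant W_\bd$ be simply transitive, and let $g_a=(a,\tau_a)$ be its element sending $0$ to $a$. Put $x*y=\tau_x^{-1}(y)$. Then $g_xg_{x*y}=g_{x+y}=g_yg_{y*x}$, which gives \eqref{eq:cycle}. Since $d_{x*y}=d_y$, the homomorphism $\pi$ above is defined. It sends $x$ to $g_x$, so its image lies in $G$ and $\pi(\nu(a))=g_a$. Hence $\pi(M)=G$ and $\pi(z_x)=g_0=1$, and in particular $\bd$ is a weight.
\end{proof}

\subsection{Normal elements}

We shall need to factorise normal elements of $A_e$, which is not known to have any unique factorisation property. The following general fact will be enough. A related result for PI algebras is that their ozone groups are abelian \cite{LWZ}.

\begin{lemma}\label{lem:normal}
Let $B$ be a noetherian connected graded domain. If $p,q\in B$ are nonzero homogeneous normal elements, then $pq\sim qp$.
\end{lemma}
\begin{proof}
Let $Q$ be the quotient division ring of $B$. For a nonzero homogeneous normal element $r$, write $\sigma_r$ for the graded automorphism $b\mapsto rbr^{-1}$ of $B$.

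We claim that only finitely many $\sigma_r$ arise from elements of a given degree $\delta$. The normal elements form a closed subvariety $Y\subseteq\mathbb P(B_\delta)$, defined by the conditions $\dim(rB_i+B_ir)\leqslant\dim B_i$. The restriction $\sigma_r|_{B_i}$ is the unique solution of the linear equations $\sigma_r(b)r=rb$. By Cramer's rule, $[r]\mapsto\sigma_r|_{B_i}$ is therefore a morphism $Y\to\End_\Bbbk(B_i)$. It is constant on each irreducible component of the projective variety $Y$. This holds for every $i$, proving the claim.

Let $\Gamma\leqslant Q^\times$ be generated by $p$, $q$ and $\Bbbk^\times$. It acts on $B$ by graded automorphisms. By the claim, the subgroup $\Gamma_p=\{h\in\Gamma\mid\sigma_{hph^{-1}}=\sigma_p\}$ has finite index. For $h\in\Gamma_p$, the element $v=p^{-1}hph^{-1}$ commutes with $B$, so it is central in $Q$. Hence $pv^k=h^kph^{-k}$ lies in the finite-dimensional space $B_{\deg p}$ for all $k\geqslant0$. So $v$ is algebraic over $\Bbbk$, and therefore a scalar.

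The same applies to $q$, so the image of $\Gamma_p\cap\Gamma_q$ in $\Gamma/\Bbbk^\times$ is central and of finite index. By Schur's theorem, $\Gamma/\Bbbk^\times$ has finite commutator subgroup. Thus a power of $pqp^{-1}q^{-1}$ is a scalar. This element is then algebraic over $\Bbbk$, and so is a scalar itself.
\end{proof}

\subsection{The cycle set of a dual reflection group}\label{sub:cycle}

In this subsection $G$ is a dual reflection group for $A$, and $B$, $f_g$, $X$ and $P$ are as in and after Theorem \ref{thm:KKZ}.

Let $\cN$ be the monoid of nonzero homogeneous normal elements of $B$ modulo scalars. It is commutative by Lemma \ref{lem:normal}, and $p$ divides $q$ in $\cN$ if and only if $q\in pB$. An element of $\cN$ is \emph{irreducible} if it has positive degree and is not a product of two elements of positive degree.

Since $f_gf_h$ normalises $B$, we have $f_gf_h\sim cf_{gh}$ for some $c\in\cN$. As $\cN$ is commutative, the rule $g\cdot p=f_gpf_g^{-1}$ is an action of $G$ on $\cN$ by degree-preserving automorphisms.

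For $x\in X$ and $g\in G$, define $q_x(g)\in\cN$ by $xf_{\bar x^{-1}g}\sim q_x(g)f_g$. Then
\[
(xA)_g=q_x(g)A_g ,
\]
and $q_x(g)=1$ if and only if $f_g\in xA$. Put
\[
p_x=q_x(e)\sim xf_{\bar x^{-1}},\qquad d_x=\deg p_x\geqslant2 .
\]

\begin{lemma}\label{lem:irreducible}
Let $x,y\in X$ and $g\in G$.
\begin{enumerate}
\item The element $p_x$ is irreducible, and $q_x(g)\in\{1,p_x\}$.
\item If $x\neq y$, then $q_x(\bar y)=p_x$ and $p_x\neq p_y$ in $\cN$.
\item We have $f_gx\sim cf_{g\bar x}$, where $c\in\cN$ is either $1$ or irreducible.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L=A/xA$, so that $H_L=(1-t)H_A=(1-t)PH_B$. Call a graded vector space \emph{large} if its Hilbert series is $t^i(1-t^j)H_B$ with $j>0$. The ratio of this series to $H_L$ tends to $j/|G|>0$. By Lemma \ref{lem:dichotomy}, a submodule $L'\subseteq L$ and the quotient $L/L'$ cannot both contain large subspaces.

(1) Suppose that $p_x=qq'$ with $q,q'\in\cN$ of positive degree, and take $L'=(qA+xA)/xA$. Then $L'_e=qB/p_xB$ and $(L/L')_e=B/qB$ are both large, a contradiction. So $p_x$ is irreducible. Since $p_xf_g\in(xA)_g$, the element $q_x(g)$ divides $p_x$.

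(2) As $y\notin xA$, part (1) gives $q_x(\bar y)=p_x$. Take $L'=(yA+xA)/xA$. Then $L'_{\bar y}=yB/p_xyB$ is large. If $p_x=p_y$, then $(L/L')_e=B/p_xB$ is also large, which is impossible.

(3) Applying (1) to $A^{\op}$ gives $f_gx\sim f_{g\bar x}c'$, where $c'$ is $1$ or irreducible. The element $c$ is a conjugate of $c'$.
\end{proof}

We next construct common multiples of the elements of $X$. They will be found as generators of right ideals, by means of the following lemma.

\begin{lemma}\label{lem:free}
A finitely generated $A$-module which is free over $B$ is free over $A$.
\end{lemma}
\begin{proof}
Let $K\neq0$ be such a module and let $s<\infty$ be its projective dimension over $A$. Then $\Tor^A_s(K,-)$ is left exact and does not vanish on $\Bbbk$. The left $A$-module $A\otimes_B\Bbbk$ is finite-dimensional and nonzero, so it contains a shift of $\Bbbk$. As $A$ is free over $B$, we obtain
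\[
\Tor_s^B(K,\Bbbk)\cong\Tor^A_s(K,A\otimes_B\Bbbk)\neq0 .
\]
Hence $s=0$.
\end{proof}

For $S\subseteq X$, put $q_S(g)=\prod_{x\in S}q_x(g)$ and
\[
K_S=\bigoplus_{g\in G}q_S(g)A_g\subseteq A .
\]
In particular, $K_{\{x\}}=xA$, and $K_S\subseteq K_{S'}$ whenever $S'\subseteq S$.

\begin{proposition}\label{prop:lcm}
For each $S\subseteq X$, we have $K_S=a_SA$ for a $G$-homogeneous element $a_S$ of degree $|S|$. Moreover,
\[
P(t)=\prod_{x\in X}(1+t+\dots+t^{d_x-1}),\qquad\text{and so}\qquad |G|=\prod_{x\in X}d_x .
\]
\end{proposition}
\begin{proof}
We first show that $K_S$ is a right ideal. Let $w\in X$ and $g\in G$, and write $f_gw\sim cf_{g\bar w}$. Since $B$ and $X$ generate $A$, it suffices to show that $q_S(g\bar w)$ divides $q_S(g)c$. Each $xA$ is a right ideal, so $q_x(g\bar w)$ divides $q_x(g)c$. By Lemma \ref{lem:irreducible}(1), either $q_x(g\bar w)$ divides $q_x(g)$, or else $q_x(g)=1$ and $q_x(g\bar w)=p_x$. In the second case $p_x$ divides $c$, so $c=p_x$ by Lemma \ref{lem:irreducible}(3). By Lemma \ref{lem:irreducible}(2), this happens for at most one $x$. Taking the product over $x\in S$ in the commutative monoid $\cN$ gives the required divisibility.

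Both $K_S$ and $A$ are free of rank $|G|$ over $B$. By Lemma \ref{lem:free}, $K_S$ is free of rank one over $A$. A generator $a_S$ spans its component of lowest degree, and so is $G$-homogeneous. Comparing Hilbert series gives
\begin{equation}\label{eq:KS}
\sum_{g\in G}t^{\deg f_g}\prod_{x\in S}t^{\deg q_x(g)}=t^{\deg a_S}P(t).
\end{equation}
Differentiating at $t=1$, we find $|G|\deg a_S=\sum_{x\in S}\sum_g\deg q_x(g)$. Thus $\deg a_S$ is additive in $S$. It equals $1$ when $S=\{x\}$, so $\deg a_S=|S|$.

Now multiply \eqref{eq:KS} by $(-1)^{|S|}$ and sum over all $S\subseteq X$, to obtain
\[
\sum_{g\in G}t^{\deg f_g}\prod_{x\in X}\big(1-t^{\deg q_x(g)}\big)=(1-t)^{|X|}P(t).
\]
If $g\neq e$, then $f_g$ is a scalar multiple of a nonempty word in $X$, so $q_x(g)=1$ for some $x$. Only the term $g=e$ survives, and it equals $\prod_x(1-t^{d_x})$.
\end{proof}

\begin{proposition}\label{prop:cycle}
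The rule $p_{x*y}=x^{-1}p_yx$ in $\cN$ defines a cycle set structure on $X$, and $x(x*y)\sim y(y*x)$ in $A$. The family $\bd=(d_x)$ is a weight, the word $z_x$ represents $p_x$, and $x\mapsto\bar x$ induces an isomorphism $G(X,\bd)\to G$.
\end{proposition}
\begin{proof}
Let $x\neq y$ and $S=\{x,y\}$. By Proposition \ref{prop:lcm}, $a_S=xx'=yy'$ for some $G$-homogeneous $x',y'\in A_1$. By Lemma \ref{lem:irreducible}(2),
\[
(K_S)_{\bar x}=p_yxB ,
\]
which is zero in degrees less than $3$. Hence $x'\notin B$, and so $x'\sim x''$ for some $x''\in X$. We also have $(K_S)_{\bar x}=x(x''A)_e=xp_{x''}B$. Thus $x^{-1}p_yx=p_{x''}$ in $\cN$. This shows that $x*y$ is defined when $x\neq y$ and that $a_S\sim x(x*y)$. By symmetry, $a_S\sim y(y*x)$.

To define $x*x$, note that $x^{-1}p_xx\sim f_{\bar x^{-1}}x$ is irreducible. Choose $w\in X$ with $f_{\bar x^{-1}}\in wA$. Then $x^{-1}p_xx\in(wA)_e=p_wB$, so $x^{-1}p_xx=p_w$ in $\cN$.

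The $p_x$ are distinct and the $\bar x$ generate $G$. The action of $G$ on $\cN$ therefore permutes the $p_x$. This gives an action of $G$ on $X$ in which $\bar x^{-1}$ acts as $L_x$, and it shows that $d_{x*y}=d_y$. The relation $\bar x\,\overline{x*y}=\bar y\,\overline{y*x}$ now yields \eqref{eq:cycle}, so $X$ is a cycle set. We obtain homomorphisms
\[
\theta:M\to(A\setminus\{0\})/{\sim}\qquad\text{and}\qquad M\to G,\quad x\mapsto\bar x .
\]
The second is surjective, and $\lambda$ factors through it.

The element $p_x$ is a word in $X$ up to a scalar, so $p_x=\theta(\nu(a))$ with $|a|=d_x$. If $a_y>0$, then $\nu(a)\in yM$, so $p_x\in(yA)_e=p_yB$. Lemma \ref{lem:irreducible} then forces $y=x$. Hence $a=d_xx$ and $p_x=\theta(z_x)$. In particular, $z_x$ maps to $e\in G$, and so $\lambda_{z_x}=\id$. Thus $\bd$ is a weight and we have a surjection $G(X,\bd)\to G$. Both groups have order $\prod_xd_x$, by Lemma \ref{lem:weighted} and Proposition \ref{prop:lcm}.
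\end{proof}

\subsection{The classification}

\begin{theorem}\label{thm:criterion}
Let a finite group $G$ grade a noetherian AS regular domain $A$ which is generated in degree one. Then $A_e$ is AS regular if and only if there exist $X$, $*$ and $\bd$ satisfying conditions {\normalfont(1)--(3)} of Theorem \ref{thm:introCriterion}. In this case $A_e$ is generated by $U=A_1\cap A_e$ and the words $z_x$, and it has the same global dimension as $A$.
\end{theorem}
\begin{proof}
If $A_e$ is AS regular, then (1) holds by Theorem \ref{thm:KKZ}, and (2) and (3) hold by Proposition \ref{prop:cycle}.

Conversely, assume (1)--(3). By (2), each element of $M$ determines an element of $A$ up to a nonzero scalar. Let $B$ be the subalgebra generated by $U$ and the $z_x$. By (3), $B\subseteq A_e$. By (1) and Lemma \ref{lem:weighted}, we have $xB=Bx$ for all $x\in X$, and hence
\[
A=\sum_{a\in\mathcal B}\nu(a)B=\sum_{a\in\mathcal B}B\nu(a).
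\]
By (3), the elements $\nu(a)$ with $a\in\mathcal B$ have distinct $G$-degrees. So $B=A_e$, and $A$ is free of rank $|G|$ over $B$ on both sides.

A finite free resolution of $\Bbbk$ over $A$ is also one over $B$, so $B$ has finite global dimension. It has finite GK dimension because it is a subalgebra of $A$. Finally, ignoring degree shifts,
\[
\Ext^i_B(\Bbbk,B)^{\oplus|G|}\cong\Ext^i_B(\Bbbk,A)\cong\Ext^i_A(\Bbbk\otimes_BA,A).
\]
Let $m$ be the global dimension of $A$. Since $\Bbbk\otimes_BA$ has dimension $|G|$, the last group vanishes for $i\neq m$ and has dimension $|G|$ for $i=m$. The same holds on the other side, so $B$ is AS regular of dimension $m$.
\end{proof}

\begin{theorem}\label{thm:groups}
Conditions {\normalfont(1)--(3)} of Theorem \ref{thm:introGroups} are equivalent. Moreover, $G(X,\bd)$ is a dual reflection group for every twisted structure algebra $\Bbbk^\alpha M$ of $X$.
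\end{theorem}
\begin{proof}
Proposition \ref{prop:cycle} shows that (1) implies (2), and Lemma \ref{lem:weighted} shows that (2) and (3) are equivalent. The map $M\to G(X,\bd)$ grades the noetherian AS regular domain $\Bbbk^\alpha M$. This grading satisfies the conditions of Theorem \ref{thm:criterion} with $U=0$, so (2) implies (1).
\end{proof}

\section{Noetherian Artin--Schelter regular algebras are domains}

In the next section we shall need to know that certain factor rings of $A_e$ are domains. Our argument is modelled on the commutative fact that a module with a finite free resolution and nonzero Euler characteristic is faithful. Constructing the necessary trace map requires an isomorphism between the left and right duals of a bimodule, and this comes from Van den Bergh's work \cite{VdB}. Bimodule duality has also been applied recently to skew field extensions \cite{LT}.

Let $R$ be a noetherian AS regular algebra. We work in the derived category $\mathsf D$ of graded $R$-bimodules, whose morphisms preserve degree. Let $\mu$ be the Nakayama automorphism of $R$, and let $\omega={}^\mu R(-\ell)$ be the graded dual of the top local cohomology of $R$; see \cite[Lemma 3.5]{RRZ}. If $W$ is a graded bimodule which is finitely generated on each side, then
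\begin{equation}\label{eq:VdB}
\RHom_R(W,\omega)\cong\RHom_{R^{\op}}(W,\omega)\quad\text{in }\mathsf D.
\end{equation}
Here $\RHom_R$ uses the left module structures and $\RHom_{R^{\op}}$ the right ones. Indeed, by local duality \cite[Theorem 5.1]{VdB}, the two sides are the graded duals of the left and right local cohomology of $W$, with the same shift. These agree by \cite[Corollary 4.8]{VdB}, which applies because $R$ satisfies the condition $\chi$ on both sides \cite[Theorem 8.1]{AZ}.

\begin{lemma}\label{lem:trace}
Let $T$ be a graded two-sided ideal of $R$ with $\mu(T)=T$. If the right annihilator $\rann T$ is nonzero, then $T=0$.
\end{lemma}
\begin{proof}
Put $W=R/T$, and write $W^l=\RHom_R(W,R)$ and $W^r=\RHom_{R^{\op}}(W,R)$. Since $\omega$ is invertible, \eqref{eq:VdB} says that $W^l\otimes_R\omega\cong\omega\otimes_RW^r$. Thus $W^l$ is obtained from $W^r$ by twisting both actions by $\mu$. This twist commutes with taking duals, and it fixes $W$ up to isomorphism because $\mu(T)=T$. Hence $W^l\cong W^r$ in $\mathsf D$.

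As a right module, $W$ has a finite resolution by finitely generated free modules. Therefore
\[
W\otimes^{\mathbf L}_RW^l\cong W\otimes^{\mathbf L}_RW^r\cong\RHom_{R^{\op}}(W,W)\quad\text{in }\mathsf D,
\]
and the zeroth cohomology of this complex is the graded bimodule $\End_{R^{\op}}(R/T)\cong R/T$. The evaluation morphism $W\otimes^{\mathbf L}_RW^l\to R$ thus induces a degree-preserving bimodule map
\[
\phi:R/T\to R .
\]
The image of $\phi$ contains $f(w)$ for every $w\in W$ and every left module map $f:W\to R$. So it contains $\rann T$, and $\phi\neq0$. It follows that $\phi(1)$ is a nonzero element of $R_0=\Bbbk$. Since $T\phi(1)=0$, we conclude that $T=0$.
\end{proof}

\begin{theorem}\label{thm:domain}
Every noetherian AS regular algebra $R$ is a domain.
\end{theorem}
\begin{proof}
For a finitely generated module $K$, put $\rk K=\chi_K(1)=\lim_{t\to1^-}H_K/H_R$. This is a nonnegative integer. It is additive on short exact sequences and invariant under shifts, and $\rk R=1$.

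Let $T$ be the largest graded right ideal of rank $0$. For homogeneous $r$, the right ideal $rT$ is a quotient of a shift of $T$, so $T$ is two-sided. Graded automorphisms preserve Hilbert series, so $\mu(T)=T$. Choose homogeneous $t_1,\dots,t_k$ with $T=\sum_iRt_i$. Then $R/\rann T$ embeds in a sum of shifts of the modules $t_iR\subseteq T$, so it has rank $0$. Hence $\rann T\neq0$, and Lemma \ref{lem:trace} gives $T=0$.

Now let $r\neq0$ be homogeneous. Since $T=0$, we have $\rk rR=1$. So $\rann r$ has rank $0$, and is therefore zero. As $R$ is $\NN$-graded, it is a domain.
\end{proof}

\section{The structure algebra and the covariant ring}

We return to the notation of Section \ref{sub:cycle}. Write $n=|X|$, and let $m$ be the global dimension of $A$. For $S\subseteq X$, set
\[
B_S=B\Big/\sum_{x\in S}p_xB,\qquad L_S=A\Big/\sum_{x\in S}xA .
\]
The component $(L_S)_g$ is $B_Sf_g$ if $q_x(g)=p_x$ for all $x\in S$, and is zero otherwise. So $L_S$ is a $(B_S,A)$-bimodule which is free of finite rank as a left $B_S$-module.

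\begin{proposition}\label{prop:regular}
For each $S\subseteq X$, the elements $p_x$ with $x\in S$ form a regular sequence in $B$, the algebra $B_S$ is AS regular of dimension $m-|S|$, and $H_{L_S}=(1-t)^{|S|}H_A$.
\end{proposition}
\begin{proof}
We use induction on $|S|$. Assume that the $p_x$ with $x\in S$ form a regular sequence. We prove the other two claims for $S$, and then show that each $p_y$ with $y\notin S$ is regular in $B_S$.

Consider the complex whose $i$th term is the direct sum of the $K_{S'}$ over all $S'\subseteq S$ with $|S'|=i$. Its differential is the alternating sum of the inclusions $K_{S'}\subseteq K_{S'\setminus\{x\}}$. If $q_x(g)=1$ for some $x\in S$, then its component of $G$-degree $g$ is the cone of an identity map, and so is exact. Otherwise this component is $\mathcal K f_g$, where $\mathcal K$ is the Koszul complex with terms $\big(\prod_{x\in S'}p_x\big)B$. The complex $\mathcal K$ is exact in positive degrees. Indeed, adjoining an element $p$ to the sequence replaces $\mathcal K$ by the cone of $p\mathcal K\subseteq\mathcal K$, and this inclusion induces multiplication by $p$ on $H_0$.

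By Proposition \ref{prop:lcm}, we have thus found a free resolution of $L_S$ whose $i$th term is $A(-i)^{\binom{|S|}{i}}$. Hence $H_{L_S}=(1-t)^{|S|}H_A$, and $\Tor_i^A(L_S,\Bbbk)$ is concentrated in degree $i$.

Let $F$ and $F'$ be the minimal free resolutions of the left module $\Bbbk$ over $A$ and $B_S$, respectively. Then $Y=L_S\otimes_AF$ is a bounded complex of free left $B_S$-modules with $H_0(Y)=\Bbbk$, and $H_i(Y)$ is concentrated in degree $i$. The identity of $\Bbbk$ lifts to a chain map $Y\to F'$. It also lifts to a chain map $F'\to Y$. To see this, note that the obstruction to extending a lift from $F'_i$ to $F'_{i+1}$ is a degree-preserving map $F'_{i+1}\to H_i(Y)$. This map is zero because $F'_{i+1}$ is generated in degrees at least $i+1$. By minimality, the composite $F'\to Y\to F'$ is an isomorphism. So $F'$ is bounded, and $B_S$ has finite global dimension. Rees's lemma gives $\Ext^i_{B_S}(\Bbbk,B_S)\cong\Ext_B^{i+|S|}(\Bbbk,B)$ up to shift, on both sides. Therefore $B_S$ is AS regular of dimension $m-|S|$.

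By Theorem \ref{thm:domain}, $B_S$ is a domain, so it remains to show that $p_y\neq0$ in $B_S$ for $y\notin S$. Suppose otherwise, and let $L'$ be the image of $yA$ in $L_S$. Then $L'_{\bar y}=B_Sy$ and $(L_S/L')_e=B_S$. However,
\[
\frac{H_{B_S}}{H_{L_S}}=\frac{\prod_{x\in S}(1-t^{d_x})}{(1-t)^{|S|}P(t)}\longrightarrow\frac{\prod_{x\in S}d_x}{|G|}>0\quad\text{as }t\to1^-,
\]
which contradicts Lemma \ref{lem:dichotomy}.
\end{proof}

\begin{theorem}\label{thm:structure}
Let $G$ be a dual reflection group for $A$.
\begin{enumerate}
\item The algebra $C=A/\langle X\rangle$ is AS regular of dimension $m-n$.
\item The subalgebra generated by $X$ is a twisted structure algebra $\Bbbk^\alpha M$, and $A$ is free over it on both sides.
\item We have $n\leqslant m$. Equality holds if and only if $A_1\cap A_e=0$, and then $A=\Bbbk^\alpha M$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Since $Bx=xB$ for all $x\in X$, we have $\langle X\rangle=\sum_xxA$. Thus $C=L_X=B_X$, and Proposition \ref{prop:regular} applies.

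(2) For $u\in M$, choose $\tilde u\in A$ representing $\theta(u)$, with $\tilde1=1$. Then $\tilde u\tilde v=\alpha(u,v)\widetilde{uv}$ for a normalised $2$-cocycle $\alpha$. This gives a homomorphism $\Bbbk^\alpha M\to A$ whose image is generated by $X$. Let $V$ be a graded complement to $\sum_xxA$ in $A$. By induction on degree, the multiplication map $\Bbbk^\alpha M\otimes V\to A$ is onto. Since $H_V=H_C=(1-t)^nH_A$, its source and target have the same Hilbert series, so it is bijective. The other side is symmetric.

(3) By (1), $n\leqslant m$, with equality if and only if $C=\Bbbk$. Now $C$ is generated by $C_1\cong A_1\cap A_e$, and if $C=\Bbbk$ then $X$ generates $A$.
\end{proof}

\begin{corollary}\label{cor:dimension}
The dual reflection groups for algebras of global dimension $m$ are exactly the groups $G(X,\bd)$ with $|X|\leqslant m$.
\end{corollary}
\begin{proof}
One inclusion follows from Proposition \ref{prop:cycle} and Theorem \ref{thm:structure}(3). For the other, adjoin $m-|X|$ central variables of $G$-degree $e$ to $\Bbbk M$ and apply Theorem \ref{thm:criterion}.
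\end{proof}

\subsection{The covariant ring}

The \emph{covariant ring} is $A^{\mathrm{cov}}=A/AB_{\geqslant1}$. By Theorem \ref{thm:KKZ}, it is an algebra with basis given by the images of the $f_g$. A connected graded algebra is a \emph{complete intersection of GK type} if its Ext algebra has finite GK dimension \cite{KKZci}.

\begin{proposition}
We have $A^{\mathrm{cov}}\cong\Bbbk^\alpha M/\langle z_x\mid x\in X\rangle$ and
\[
\sum_{i\geqslant0}\dim_\Bbbk\Ext^i_{A^{\mathrm{cov}}}(\Bbbk,\Bbbk)\,t^i=\frac1{(1-t)^n}.
\]
In particular, $A^{\mathrm{cov}}$ is a complete intersection of GK type.
\end{proposition}
\begin{proof}
Write $R=\Bbbk^\alpha M$ and $I=\sum_xz_xR$. By Lemma \ref{lem:weighted}, $I$ is a two-sided ideal of codimension $|G|$. The map $R\to A^{\mathrm{cov}}$ is onto and kills $I$, so $R/I\cong A^{\mathrm{cov}}$.

By \eqref{eq:I}, $\nu(a)R$ has basis $\{\nu(b)\mid b\geqslant a\}$. The subspace $\nu(a)I$ is spanned by those $\nu(b)$ which also satisfy $b_x\geqslant a_x+d_x$ for some $x$. For $j\in\NN^X$, define $a(j)\in\NN^X$ by $a(j)_x=d_x\lfloor j_x/2\rfloor+(j_x\bmod2)$, and put
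\[
F_j=\nu(a(j))R\big/\nu(a(j))I .
\]
This is a free $R/I$-module of rank one. When $j_x>0$, inclusion induces a map $F_j\to F_{j-x}$. With the usual signs, these maps give a differential on $\bigoplus_jF_j$, with $F_j$ in homological degree $|j|$.

In the bases $\{\nu(b)\}$, this differential depends only on $\bd$, and not on $*$ or $\alpha$. When $x*y=y$ and $\alpha=1$, it is the tensor product of the periodic resolutions of $\Bbbk$ over the algebras $\Bbbk[x]/(x^{d_x})$. It is therefore a free resolution of $\Bbbk$ in every case, and it is minimal because $d_x\geqslant2$.
\end{proof}

\section{Examples and non-examples}

\subsection{Examples in the recent literature}

\begin{example}
There are five cycle sets on $X=\{x,y,z\}$ up to isomorphism \cite{ESS}. Their weights and groups are listed below, where $\Gamma_k=\langle a,b\mid a^2=b^2,\ (ab)^k=1\rangle$ and $\Delta_k$ is the group of order $27k^3$ from \cite{BR}.
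\[
\begin{array}{ccc|c|c}
L_x&L_y&L_z&(d_x,d_y,d_z)&G(X,\bd)\\\hline
\id&\id&\id&(j,k,l)&C_j\times C_k\times C_l\\
\id&\id&(x\;y)&(k,k,2l)&(C_k\times C_k)\rtimes C_{2l}\\
(x\;y)&(x\;y)&\id&(2k,2k,l)&\Gamma_k\times C_l\\
(x\;y)&(x\;y)&(x\;y)&(2k,2k,2l)&\Gamma_k\rtimes C_{2l}\\
(x\;z\;y)&(x\;z\;y)&(x\;z\;y)&(3k,3k,3k)&\Delta_k
\end{array}
\]
The last four rows are the families found in \cite[Theorem 1.2]{BR}. Nonconstant weights are needed in Theorem \ref{thm:introGroups}. For instance, the second row contains $C_3\wr C_2$. This group is not cyclic and its order $18$ is not a perfect power, so it does not occur in Theorem \ref{thm:Crawford}.
\end{example}

\begin{example}
Let $A$ be generated by $u$, $v$ and a central element $x$, subject to $uv-vu=x^2$. Grade $A$ by $C_2$, with $u,v\in A_e$ and $x\notin A_e$. Theorem \ref{thm:criterion} applies with $X=\{x\}$ and $d_x=2$, and $A_e$ is the enveloping algebra of the Heisenberg Lie algebra. Here $p_x=uv-vu$ is not a minimal generator of $A_e$, and the surjection $A\to C=\Bbbk[u,v]$ has no graded algebra section. So the extension in Theorem \ref{thm:structure} need not split.
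\end{example}

\subsection{Groups which are not dual reflection groups}

The proof of solvability below is the one used for structure groups in \cite{ESS}.

\begin{proposition}\label{prop:solvable}
Every dual reflection group $G=G(X,\bd)$ is solvable and maps onto $\ZZ/d_x$ for each $x\in X$. In particular, every prime dividing $|G|$ divides $|G/[G,G]|$.
\end{proposition}
\begin{proof}
View $G$ as a simply transitive subgroup of $W_\bd$. For a prime $p$, the elements $(a,\sigma)\in G$ such that $a$ has order prime to $p$ form a Hall $p'$-subgroup. So $G$ is solvable by Hall's theorem. The map $(a,\sigma)\mapsto\sum_{d_y=d_x}a_y$ is a surjective homomorphism $G\to\ZZ/d_x$.
\end{proof}

For example, $S_k$ is not a dual reflection group for $k\geqslant3$, and neither is $A_k$ for $k\geqslant4$.

\begin{proposition}
The only nonabelian dihedral group which is a dual reflection group is the one of order $8$. No generalised quaternion $2$-group is a dual reflection group.
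\end{proposition}
\begin{proof}
Suppose that $G=G(X,\bd)$ is a nonabelian group of one of these two kinds, and let $n=|X|$. Its abelianisation has exponent $2$, so $d_x=2$ for all $x$ by Proposition \ref{prop:solvable}. Thus $|G|=2^n$ with $n\geqslant3$, and $G$ acts transitively on $(\ZZ/2)^n$ by isometries of the Hamming distance.

There is an element $g=(a,\sigma)\in G$ of order $2^{n-1}$ whose only conjugates are $g^{\pm1}$. The order of $\sigma$ is a power of $2$, so it is at most $n$. The order of $g$ is at most twice that of $\sigma$. Hence $2^{n-1}\leqslant2n$, which gives $n\leqslant4$.

Suppose that $n=4$, so that $\sigma$ is a $4$-cycle. For $h\in G$ and $v\in(\ZZ/2)^4$,
\[
\operatorname{dist}(hv,ghv)=\operatorname{dist}(v,g^{\pm1}v)=\operatorname{dist}(v,gv).
\]
By transitivity, the Hamming weight of $gv-v=a+(\sigma(v)-v)$ is independent of $v$. But $\sigma(v)-v$ runs through all vectors of even weight, so $gv-v$ runs through all vectors whose weight has the same parity as that of $a$. These do not all have the same weight, a contradiction.

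Hence $n=3$, and $G$ is a group of order $8$ consisting of signed $3\times3$ permutation matrices. The quaternion group has no faithful real representation of dimension $3$, so $G$ is dihedral. This group does occur \cite[Example 3.7]{KKZ}: take $\bd=(2,2,2)$ in the second row of the table above.
\end{proof}

\end{document}
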